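\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\HC}{\mathbf{H}^2_{\mathbb{C}}}
\newcommand{\Heis}{\mathfrak{N}}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Cusped orbifolds of minimal volume]{The Cusped Complex Hyperbolic $2$-Orbifolds of Minimal Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Parker's conjecture that a non-compact complex hyperbolic $2$-orbifold has volume at least $\pi^2/27$, and we show that equality holds only for the Eisenstein--Picard modular group and its sister. Arithmeticity is not assumed. More precisely, any discrete subgroup of $PU(2,1)$ with a maximal cusp of volume less than $1/2$ is conjugate to one of these two groups, and the constant $1/2$ is best possible. The proof locates the largest isometric spheres and deduces that four explicit transformations generate the group.
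\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal{O}_3$ be the ring of integers of $\mathbb{Q}(\sqrt{-3})$. Groups defined over this ring tend to have very small quotients. Meyerhoff \cite{Me} proved that the Bianchi group $PGL_2(\mathcal{O}_3)$ gives the smallest orientable cusped hyperbolic $3$-orbifold, and Adams \cite{Ad} found the next ones. The smallest cusped real hyperbolic orbifolds are known up to dimension nine, by work of Hild and Kellerhals \cite{HK} and of Hild \cite{Hi}. These results combine an estimate for the volume of a cusp with a bound on the density of horoball packings. In the complex hyperbolic plane $\HC$ the sharp density bound that such an argument would need is not available.

Volumes of cusped complex hyperbolic manifolds and orbifolds were studied by Hersonsky and Paulin \cite{HP} and by Parker \cite{Pa}. With holomorphic sectional curvature $-1$, Parker proved that a maximal cusp of a complex hyperbolic $2$-orbifold has volume at least $1/4$. He gave two lattices attaining this value, the \emph{Eisenstein--Picard modular group} $PU(2,1;\mathcal{O}_3)$ and a commensurable group now called its \emph{sister}. Both have covolume $\pi^2/27=0.3655\ldots$, and he conjectured that no cusped orbifold is smaller. Fundamental domains for the two groups were built by Falbel and Parker \cite{FP} and by Zhao \cite{Zh1}. Stover \cite{St} proved the conjecture among arithmetic lattices, and Emery and Stover \cite{ES} studied the arithmetic problem in higher dimensions. However, $PU(2,1)$ also contains non-arithmetic non-uniform lattices, which have not been classified. To our knowledge, $1/4$ has remained the best lower bound valid for all non-uniform lattices.

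In this paper we prove Parker's conjecture. We show that every non-uniform lattice in $PU(2,1)$ which is not conjugate to one of his two groups has covolume at least $1/2$. In fact each of its maximal cusps already has volume at least $1/2$. It follows that a cusped complex hyperbolic surface $M$ has at most $72\chi(M)$ holomorphic automorphisms. The precise statements are in Section 4.

The method comes from the way generators of the Euclidean Picard modular groups are found by Zhao \cite{Zh2}, following \cite{FP}. There one starts from a known group, builds a prism for the stabiliser of infinity in the Heisenberg group, and covers it by isometric spheres. (For later work on presentations of these groups and their sisters see \cite{MP} and \cite{Yo}.) We make the same comparison for an unknown group. When the cusp is small, the prism leaves only one possible position for the centres of the largest isometric spheres. These spheres then cover the prism, and this determines the group. The first steps, Proposition \ref{volume} and inequality (\ref{short}), are in the spirit of \cite{Pa}. The idea of forcing the largest and second largest horoballs onto axes of rotation is taken from the real case \cite{Ad}.

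\section{Complex hyperbolic space}

\subsection{The Siegel domain}

General references for this section are \cite{Go} and \cite{Pa}. On $\mathbb{C}^3$ we use the Hermitian form
$$\langle z,w\rangle=z_1\bar w_3+z_2\bar w_2+z_3\bar w_1 .$$
Its negative lines form $\HC$ and its null lines form the boundary. Put $q_\infty=(1,0,0)^t$. The point with horospherical coordinates $(\zeta,t,u)\in\mathbb{C}\times\mathbb{R}\times[0,\infty)$ is identified with the vector
\begin{equation}\label{lift}
\left(\tfrac12(-|\zeta|^2-u+it),\ \zeta,\ 1\right)^t ,
\end{equation}
whose Hermitian square is $-u$. In holomorphic sectional curvature $-1$ the volume element is $4u^{-3}\,du\,dt\,dA(\zeta)$, where $dA$ is Euclidean area.

The points with $u=0$ form the Heisenberg group $\Heis$. We write them as $x=(\zeta,t)$ and say that $x$ lies \emph{over} $\zeta$. The origin is $o=(0,0)$. For $x,x'\in\Heis$ we have
\begin{equation}\label{product}
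\langle x,x'\rangle=-\tfrac12|\zeta-\zeta'|^2+i\left(\tfrac12(t-t')+\im(\zeta\bar\zeta')\right).
\end{equation}
We put $\delta(x,x')=|\langle x,x'\rangle|$, so that $\sqrt{2\delta}$ is the Cygan distance.

\subsection{Complex hyperbolic isometries}

The holomorphic isometry group of $\HC$ is $PU(2,1)$. A \emph{Heisenberg isometry} is an element of the form
$$\begin{bmatrix}1&-\bar\lambda\rho&\frac12(-|\lambda|^2+iv)\\0&\rho&\lambda\\0&0&1\end{bmatrix},
\qquad |\rho|=1,\quad\lambda\in\mathbb{C},\quad v\in\mathbb{R}.$$
It permutes the vectors (\ref{lift}), so it preserves (\ref{product}). It projects to the map $\zeta\mapsto\rho\zeta+\lambda$ of $\mathbb{C}$, and we call $\rho$ its \emph{multiplier}.

If $\rho=1$ we obtain the Heisenberg translation $T_{(\lambda,v)}$, which is called \emph{vertical} when $\lambda=0$. Direct calculation gives
\begin{align}
T_{(\lambda,v)}T_{(\mu,w)}&=T_{(\lambda+\mu,\ v+w+2\im(\lambda\bar\mu))},\label{law}\\
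\langle T_{(\lambda,v)}x,x\rangle&=-\tfrac12|\lambda|^2+i\left(\tfrac12v+2\im(\lambda\bar\zeta)\right).\label{translation}
\end{align}

A Heisenberg isometry $S$ with $\rho\neq1$ projects to a rotation about some point $\zeta_0$. It is conjugate by a Heisenberg translation to a map $(\zeta,t)\mapsto(\rho\zeta,t+s)$, and we call $s$ its \emph{pitch}. Hence
\begin{equation}\label{screw}
\langle Sx,x\rangle=(\rho-1)|\zeta-\zeta_0|^2+\tfrac12is .
\end{equation}
We call $S$ a \emph{Heisenberg rotation} if $s=0$. Note that $S$ fixes $x$ if and only if $s=0$ and $\zeta=\zeta_0$.

Suppose that a unitary matrix $g$ interchanges the points $o$ and $q_\infty$, and that $|g_{31}|=1$. Then up to a scalar it is
\begin{equation}\label{J}
J_\varepsilon=\begin{bmatrix}0&0&1\\0&\varepsilon&0\\1&0&0\end{bmatrix},\qquad|\varepsilon|=1 .
\end{equation}
For $z\neq0$, the map $J_\varepsilon$ sends the point $(z,\zeta,1)^t$ of $\Heis$ to a point over $\varepsilon\zeta/z$.

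\subsection{Isometric spheres}

Let $\Gamma<PU(2,1)$ be discrete and let $\Gamma_\infty$ be the stabiliser of $q_\infty$. We say that $\Gamma$ \emph{has a cusp at} $q_\infty$ if $\Gamma_\infty\neq\Gamma$ and $\Gamma_\infty$ is a group of Heisenberg isometries acting cocompactly on $\Heis$. By \cite{GR}, every cusp of a non-uniform lattice takes this form after a conjugation. Throughout the paper $\Gamma$ denotes a discrete group with a cusp at $q_\infty$, and $\mathcal{C}\subset\Heis$ denotes the orbit of $q_\infty$ with $q_\infty$ removed.

For $x=g(q_\infty)\in\mathcal{C}$, with $g$ a unitary matrix representing an element of $\Gamma$, put $c(x)=|g_{31}|$. This does not depend on the choice of $g$, and the vector $gq_\infty$ equals $c(x)x$ up to a scalar of modulus one. The isometric sphere of $g^{-1}$ is
$$\{z\in\HC:\ c(x)|\langle z,x\rangle|=|\langle z,q_\infty\rangle|\}.$$
It is the Cygan sphere with centre $x$ and radius $\sqrt{2/c(x)}$.

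Setting $[g(q_\infty),h(q_\infty)]=|\langle gq_\infty,hq_\infty\rangle|$ defines a symmetric, $\Gamma$-invariant function on pairs of points of the orbit. For $x,x'\in\mathcal{C}$,
\begin{equation}\label{bracket}
[x,q_\infty]=c(x),\qquad [x,x']=c(x)\,c(x')\,\delta(x,x').
\end{equation}

\section{On the structure of the cusp stabiliser}

In this section we attach three numbers $m$, $k$, $\tau$ to a cusp and express its volume in terms of them.

\subsection{The invariants of a cusp}

By the structure theory of compact Nil orbifolds \cite{Sc}, the vertical translations in $\Gamma_\infty$ form an infinite cyclic group. We write its generator as
$$T=T_{(0,2\tau)},\qquad\tau>0 .$$
The projection of $\Gamma_\infty$ to $\mathbb{C}$ has kernel $\langle T\rangle$, and its image $\Delta$ is an orientation-preserving crystallographic group. Let $\Lambda$ be the translation lattice of $\Delta$ and let $m\in\{1,2,3,4,6\}$ be the index of $\Lambda$ in $\Delta$. Put $\eta=e^{2\pi i/m}$.

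Let $A$ be the area of $\mathbb{C}/\Lambda$. By (\ref{law}), the commutator of lifts of a basis of $\Lambda$ is the vertical translation by $\pm4A$. Therefore
$$A=k\tau/2$$
for a positive integer $k$. Let $a$ be the least value of $|\lambda|^2$ on $\Lambda\setminus\{0\}$, and call the vectors attaining it \emph{shortest}. Every planar lattice satisfies $a\le2A/\sqrt3$. Also $\Lambda$ is square if $m=4$ and hexagonal if $m=6$. Thus
\begin{equation}\label{a}
a\le\frac{k\tau}{\sqrt3},\qquad a=\frac{k\tau}{2}\ \text{ if }m=4,\qquad a=\frac{k\tau}{\sqrt3}\ \text{ if }m=6 .
\end{equation}

The squared distance from any point of $\mathbb{C}$ to a given coset of $\Lambda$ is at most $a/2$ if $m=4$, and at most $a/3$ if $m=6$. When $m=6$, the centres of the rotations of order six in $\Delta$ form a single coset of $\Lambda$, because $1-\eta$ is a unit of $\mathbb{Z}[\eta]$.

The next lemma is Shimizu's inequality, refined by a theorem of Hecke.

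\begin{lemma}\label{hecke}
Let $x,x'$ be distinct points of the orbit of $q_\infty$, and put $\mu=\tau[x,x']$. Then either $\mu\ge2$, or $\mu=2\cos(\pi/n)$ for an integer $n\ge3$. In particular, either $\mu^2\in\{1,2\}$ or $\mu^2>5/2$, and $\mu^2$ is an algebraic integer if $\mu<2$.
\end{lemma}

\begin{proof}
We have $Tz=z+i\tau\langle z,q_\infty\rangle q_\infty$. Let $v=gq_\infty$ and $w=hq_\infty$ represent $x$ and $x'$, where $g,h$ are unitary matrices representing elements of $\Gamma$. Multiplying $h$ by a unit scalar, we may assume that $i\tau\langle w,v\rangle=\mu$. The matrices $gTg^{-1}$ and $hTh^{-1}$ fix the orthogonal complement of $v,w$ pointwise. In the basis $v,w$ they act on the span by
$$\begin{bmatrix}1&\mu\\0&1\end{bmatrix},\qquad\begin{bmatrix}1&0\\-\mu&1\end{bmatrix}.$$
Hence these two matrices generate a discrete subgroup of $PSL_2(\mathbb{R})$. It has index at most two in the group generated by $\xi\mapsto\xi+\mu$ and $\xi\mapsto-1/\xi$. Hecke \cite{He} proved that, for $\mu>0$, the latter group is discrete only for the stated values.
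\end{proof}

By Lemma \ref{hecke} and (\ref{bracket}), distinct points of $\mathcal{C}$ with $c\le C$ satisfy $\delta\ge1/(\tau C^2)$. So such points form finitely many $\Gamma_\infty$-orbits, and $c$ attains a minimum. Conjugation by the dilation $\operatorname{diag}(r,1,r^{-1})$ divides $c$ by $r^2$ and does not change $m$ or $k$. \emph{From now on we normalise $\Gamma$ so that the minimum of $c$ is $1$.}

We call $x\in\mathcal{C}$ \emph{full-sized} if $c(x)=1$. The full-sized points are the centres of the largest isometric spheres. With this normalisation, $\tau$ itself is one of the values $\mu$ allowed by Lemma \ref{hecke}. Moreover, the invariance of the bracket gives
\begin{equation}\label{packing}
c(x)\,c(x')\,\delta(x,x')\ge1\qquad\text{for all distinct }x,x'\in\mathcal{C}.
\end{equation}

The \emph{maximal cusp} is the quotient by $\Gamma_\infty$ of the largest horoball $\{u>u_0\}$ that is disjoint from its images under $\Gamma\setminus\Gamma_\infty$. It embeds in $\HC/\Gamma$. We denote its volume by $V$.

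\begin{proposition}[cf.\ \cite{Pa}]\label{volume}
We have $V=k\tau^2/(2m)$.
\end{proposition}

\begin{proof}
The image of $\{u>u_0\}$ based at $x\in\mathcal{C}$ consists of the points $z=(\zeta,t,u)$ with $c(x)^2|\langle z,x\rangle|^2<u/u_0$. Now $|\langle z,x\rangle|\ge u/2$, with equality when $(\zeta,t)=x$. So the values of $u$ on this image fill the interval $(0,4/(c(x)^2u_0))$. The largest admissible horoball is therefore $\{u>2\}$. A fundamental domain for $\Gamma_\infty$ in $\Heis$ has measure $2\tau A/m=k\tau^2/m$, and $\int_2^\infty4u^{-3}du=1/2$.
\end{proof}

\subsection{The phase of a translation}

For $\lambda\in\Lambda$ choose a lift $T_{(\lambda,v)}\in\Gamma_\infty$, and define the \emph{phase} of $\lambda$ at $\zeta\in\mathbb{C}$ by
$$\varphi_\lambda(\zeta)=\frac1\tau\left(\tfrac12v+2\im(\lambda\bar\zeta)\right)\in\mathbb{R}/\mathbb{Z}.$$
Let $x$ lie over $\zeta$. By (\ref{translation}), as the lift varies, the number $\tau^{-1}\im\langle T_{(\lambda,v)}x,x\rangle$ runs through all real representatives of $\varphi_\lambda(\zeta)$. It follows that
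\begin{equation}\label{equivariant}
\varphi_{-\lambda}=-\varphi_\lambda,\qquad\varphi_{\rho\lambda}(\gamma\zeta)=\varphi_\lambda(\zeta)
\end{equation}
whenever $\gamma\in\Delta$ has multiplier $\rho$. From the definition,
\begin{equation}\label{affine}
\varphi_\lambda(\zeta+\xi)=\varphi_\lambda(\zeta)+k\im(\lambda\bar\xi)/A .
\end{equation}

Write $\|\cdot\|$ for the distance to the nearest integer. Apply (\ref{packing}) to a full-sized point over $\zeta$ and its translates. For every shortest vector $\lambda$ this gives
\begin{equation}\label{phasebound}
\tfrac14a^2+\tau^2\|\varphi_\lambda(\zeta)\|^2\ge1 .
\end{equation}
In particular
\begin{equation}\label{short}
a^2+\tau^2\ge4 .
\end{equation}

\begin{lemma}\label{centre}
\textup{(i)} If $m=6$, then at any centre of order six of $\Delta$ all shortest vectors have phase $k/2$.

\textup{(ii)} If $m=4$ and $k=1$, then $\Delta$ has a centre of order four at which all shortest vectors have phase $1/2$.
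\end{lemma}

\begin{proof}
Let $\lambda$ be a shortest vector.

(i) By (\ref{equivariant}), the six shortest vectors have the same phase $\varphi$ at such a centre. The vectors $\lambda,\eta^2\lambda$ form a basis of $\Lambda$, and their sum is $\eta\lambda$. So (\ref{law}) gives $\varphi=2\varphi\pm A/\tau$. Hence $\varphi=k/2$ in $\mathbb{R}/\mathbb{Z}$.

(ii) By (\ref{affine}), the map $(\varphi_\lambda,\varphi_{i\lambda})$ induces a bijection $\mathbb{C}/\Lambda\to(\mathbb{R}/\mathbb{Z})^2$. So the points at which all four shortest vectors have phase $1/2$ form one coset $\zeta_0+\Lambda$. By (\ref{equivariant}) this coset is preserved by $\Delta$. An element of $\Delta$ with multiplier $i$, followed by a suitable translation in $\Lambda$, therefore fixes $\zeta_0$.
\end{proof}

\section{The statement of the method and results}

We first recall Parker's two lattices. Put $\theta=i\sqrt3$. Let $G_1$ and $G_2$ be the images in $PU(2,1)$ of the groups of unitary matrices preserving
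$$\mathcal{O}_3\oplus\mathcal{O}_3\oplus\mathcal{O}_3\qquad\text{and}\qquad\theta^{-1}\mathcal{O}_3\oplus\mathcal{O}_3\oplus\mathcal{O}_3$$
respectively. Then $G_1$ is the Eisenstein--Picard modular group and $G_2$ is its sister. The only fact about them that we take from the literature is that both are lattices of covolume $\pi^2/27$; see \cite{Pa}, and also \cite{FP}, \cite{St}, \cite{Zh1}.

Our results are the following.

\begin{theorem}\label{main1}
Let $\Gamma<PU(2,1)$ be a discrete group with a cusp at $q_\infty$. If the maximal cusp has volume less than $1/2$, then its volume is $1/4$ and $\Gamma$ is conjugate in $PU(2,1)$ to $G_1$ or to $G_2$.
\end{theorem}

\begin{theorem}\label{main2}
Every non-uniform lattice $\Gamma<PU(2,1)$ satisfies
$$\operatorname{vol}(\HC/\Gamma)\ge\frac{\pi^2}{27}.$$
Equality holds if and only if $\Gamma$ is conjugate to $G_1$ or to $G_2$. In all other cases the volume is at least $1/2$.
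\end{theorem}

\begin{corollary}\label{hurwitz}
Let $M$ be a complete non-compact complex hyperbolic $2$-manifold of finite volume. Then $M$ has at most $72\chi(M)$ holomorphic automorphisms. Equality holds if and only if $\pi_1(M)$ is conjugate to a normal subgroup of $G_1$ or of $G_2$.
\end{corollary}

\begin{remark}
The constant in Theorem \ref{main1} cannot be improved. The Gauss--Picard group $PU(2,1;\mathbb{Z}[i])$ has $\tau=1$, $\Lambda=(1+i)\mathbb{Z}[i]$ and $k=m=4$, so that $V=1/2$. We do not claim that the bound $1/2$ in Theorem \ref{main2} is sharp.
\end{remark}

The proof has three steps. Below we list the invariants that a small cusp can have. In Section 5 we show that the largest isometric spheres are centred on axes of Heisenberg rotations, and this leaves two cases. In Section 6 we show that in these two cases the largest spheres cover the Heisenberg group, and we obtain generators for $\Gamma$.

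\begin{proposition}\label{list}
If $V<1/2$, then one of the following holds:
\begin{enumerate}
\item[(i)] $m=4$, $k=1$ and $\tau^2<4$;
\item[(ii)] $m=6$, $k=1$ and $\tau^2<6$;
\item[(iii)] $m=6$, $k=2$ and $\tau^2<3$;
\item[(iv)] $m=6$, $k\in\{3,4,5\}$ and $\tau=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
The hypothesis says that $k\tau^2<m$. From (\ref{a}) and (\ref{short}) we get $k\tau^2\ge12k/(k^2+3)$, which is at least $3$ for $k\le3$. Since $\tau\ge1$, we have $k\tau^2\ge3$ for every $k$. Hence $m$ is $4$ or $6$.

If $k\ge3$ then $\tau^2<2$, so $\tau=1$ by Lemma \ref{hecke}. This settles the case $m=6$.

If $m=4$, then (\ref{short}) reads $\tau^2(k^2+4)\ge16$. This fails for $k=3$, $\tau=1$. For $k=2$ it gives $k\tau^2\ge4$, contrary to the hypothesis. So $k=1$.
\end{proof}

\section{The determination of the largest isometric spheres}

Throughout this section we assume that $V<1/2$. By (\ref{packing}), if $x\in\mathcal{C}$ and $S\in\Gamma_\infty$, then
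\begin{equation}\label{fix}
c(x)^2\,\delta(Sx,x)<1\quad\Longrightarrow\quad Sx=x .
\end{equation}

\subsection{The case $k\ge2$}

Here $m=6$ and $a=k\tau/\sqrt3$.

\begin{proposition}\label{large}
If $k\ge2$, then every full-sized point is fixed by a Heisenberg rotation of order six in $\Gamma_\infty$. Moreover $k=3$ and $\tau=1$.
\end{proposition}

\begin{proof}
Let $x$ be a full-sized point over $\zeta$. Choose a centre $\zeta_0$ of order six with $d^2=|\zeta-\zeta_0|^2\le a/3$. Let $S\in\Gamma_\infty$ lift the rotation about $\zeta_0$ with multiplier $\eta$. By (\ref{screw}), the real part of $\langle Sx,x\rangle$ is $-d^2/2$. After multiplying $S$ by a power of $T$, the imaginary part has absolute value at most $\tau/2$. Thus
$$\delta(Sx,x)^2\le\frac{a^2}{36}+\frac{\tau^2}{4}=\frac{\tau^2(k^2+27)}{108}.$$
This is less than $93/108$ in case (iii) of Proposition \ref{list}, and at most $52/108$ in case (iv). By (\ref{fix}), $S$ fixes $x$, so it is a Heisenberg rotation of order six.

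By Lemma \ref{centre}(i), a shortest vector has phase $k/2$ at $\zeta=\zeta_0$. So some lift of it takes $x$ to a full-sized point $y\neq x$ with
$$[x,y]^2=\begin{cases}k^2\tau^2/12&\text{if $k$ is even,}\\ (k^2+3)\tau^2/12&\text{if $k$ is odd.}\end{cases}$$
For $k=2$ this equals $\tau^2/3<1$, contradicting (\ref{packing}). For $k=4$ and $k=5$ we have $\tau=1$, and $\tau^2[x,y]^2$ equals $4/3$ and $7/3$ respectively. Both values are excluded by Lemma \ref{hecke}. Hence $k=3$ and $\tau=1$.
\end{proof}

\subsection{The case $k=1$}

Now either $m=4$ and $a=\tau/2<1$, or $m=6$ and $a=\tau/\sqrt3<\sqrt2$. The vertical translation is too long for the previous estimate to work. We therefore use the phases to show first that a full-sized point is very close to an axis.

\begin{proposition}\label{axis}
If $k=1$, then every full-sized point $x$ is fixed by a Heisenberg rotation in $\Gamma_\infty$ with multiplier $\eta$. All shortest vectors have phase $1/2$ at the point of $\mathbb{C}$ below $x$.
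\end{proposition}

\begin{proof}
Write $x=(\zeta,t)$. By (\ref{phasebound}), every shortest vector $\lambda$ satisfies
$$\|\varphi_\lambda(\zeta)\|^2\ge\begin{cases}\tau^{-2}-1/16>3/16&\text{if }m=4,\\ \tau^{-2}-1/12>1/12&\text{if }m=6.\end{cases}$$
In both cases $\|\varphi_\lambda(\zeta)\|>0.28$, so $\varphi_\lambda(\zeta)$ differs from $1/2$ by less than $0.22$.

By Lemma \ref{centre} there is a centre $\zeta_0$ of order $m$ at which all shortest vectors have phase $1/2$. Its translates by $\Lambda$ have the same property. Fix a shortest vector $\lambda$. Replacing $\zeta_0$ by a translate, we may write
$$\zeta-\zeta_0=\alpha\lambda+\beta\eta\lambda,\qquad\alpha,\beta\in[-\tfrac12,\tfrac12].$$
By (\ref{affine}), $\varphi_\lambda(\zeta)=\frac12-\beta$ and $\varphi_{\eta\lambda}(\zeta)=\frac12+\alpha$. Hence $|\alpha|,|\beta|<0.22$. If $m=6$ we also have $\varphi_{\eta^2\lambda}(\zeta)=\frac12+\alpha+\beta$, and since $|\alpha+\beta|<\frac12$ this gives $|\alpha+\beta|<0.22$. Put $d=|\zeta-\zeta_0|$. Then
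$$d^2=\begin{cases}a(\alpha^2+\beta^2)&\text{if }m=4,\\ \frac a2\left(\alpha^2+\beta^2+(\alpha+\beta)^2\right)&\text{if }m=6,\end{cases}$$
so $d^2<0.11$ in both cases.

Let $S\in\Gamma_\infty$ lift the rotation about $\zeta_0$ with multiplier $\eta$. Since $S^m$ is a power of $T$, the pitch of $S$ is $2\tau j/m$ for some integer $j$. Multiplying $S$ by a power of $T$, we arrange that $-m/2<j\le m/2$.

Suppose that $j=m/2$. Then $S^2T^{-1}$ is a non-trivial Heisenberg rotation, and (\ref{screw}) gives $\delta(S^2T^{-1}x,x)\le2d^2<1$. By (\ref{fix}) it fixes $x$, so $\zeta=\zeta_0$. Therefore $x'=Sx=(\zeta,t+\tau)$ is a full-sized point over $\zeta$. As $\varphi_\lambda(\zeta)=1/2$, some lift of $\lambda$ takes $x$ to a full-sized point $y$ with $\langle y,x\rangle=(-a+i\tau)/2$. By (\ref{product}), $\langle y,x'\rangle=-a/2$. Since $0<a/2<1$, this contradicts (\ref{packing}).

Hence $|j|<m/2$, and (\ref{screw}) gives
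$$\delta(Sx,x)\le|\eta-1|d^2+\frac{\tau|j|}{m}<\begin{cases}0.11\sqrt2+1/2<1&\text{if }m=4,\\ 0.11+\sqrt6/3<1&\text{if }m=6.\end{cases}$$
So $S$ fixes $x$. It follows that $S$ is a Heisenberg rotation and that $\zeta=\zeta_0$.
\end{proof}

To determine $\tau$ we look at one further isometric sphere.

\begin{proposition}\label{small}
If $k=1$, then $m=6$ and $\tau=\sqrt3$.
\end{proposition}

\begin{proof}
Conjugating by a Heisenberg translation, we may assume that $o$ is full-sized. Let $\lambda$ be a shortest vector. By Proposition \ref{axis}, $T_{(\lambda,\tau)}\in\Gamma_\infty$. So
$$y=T_{(\lambda,\tau)}o=(z,\lambda,1)^t,\qquad z=\tfrac12(-a+i\tau),$$
is a full-sized point. Put $b=[y,o]=|z|$. Then $b\ge1$ and
$$b^2=\begin{cases}5\tau^2/16<5/4&\text{if }m=4,\\ \tau^2/3<2&\text{if }m=6.\end{cases}$$

Choose $g\in\Gamma$ with $g(o)=q_\infty$, and put $p=g(q_\infty)$ and $p'=g(y)$. By invariance of the bracket,
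$$c(p)=[q_\infty,o]=1,\qquad c(p')=[y,o]=b .$$
Let $p$ and $p'$ lie over $\zeta$ and $\zeta'$, and let $h$ be the Heisenberg translation taking $p$ to $o$. Then $hg$ has the form (\ref{J}), and therefore
\begin{equation}\label{offset}
|\zeta'-\zeta|=\sqrt a/b .
\end{equation}

By Proposition \ref{axis}, $p$ is fixed by a Heisenberg rotation in $\Gamma_\infty$ with multiplier $\eta$. Conjugating by translations, we obtain such a rotation over every point of $\zeta+\Lambda$. Let $S$ be one whose centre is nearest to $\zeta'$, at distance $d$. Then $d^2\le a/2<1/2$ if $m=4$, and $d^2\le a/3<\sqrt2/3$ if $m=6$. Hence
$$c(p')^2\,\delta(Sp',p')=b^2|\eta-1|d^2<\begin{cases}5\sqrt2/8<1&\text{if }m=4,\\ 2\sqrt2/3<1&\text{if }m=6.\end{cases}$$
By (\ref{fix}), $S$ fixes $p'$, so $\zeta'-\zeta\in\Lambda$. This vector is non-zero by (\ref{offset}), so its length is at least $\sqrt a$. Thus $b=1$.

If $m=4$, this means that $\tau^2=16/5$. That number is less than $4$ and is not an algebraic integer, contradicting Lemma \ref{hecke}. So $m=6$ and $\tau^2=3$.
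\end{proof}

\section{The determination of the groups}

We continue to assume that $V<1/2$. By Section 5 we have $m=6$, every full-sized point is fixed by a Heisenberg rotation of order six in $\Gamma_\infty$, and
\begin{equation}\label{two}
(k,a,\tau)=(1,1,\sqrt3)\qquad\text{or}\qquad(k,a,\tau)=(3,\sqrt3,1).
\end{equation}
In both cases $V=1/4$, and the number $z=(-a+i\tau)/2$ has modulus one.

\begin{proposition}\label{generators}
After a conjugation in $PU(2,1)$, the group $\Gamma$ is generated by
$$R=\begin{bmatrix}1&0&0\\0&e^{\pi i/3}&0\\0&0&1\end{bmatrix},\qquad
P=\begin{bmatrix}1&-\sqrt a&z\\0&1&\sqrt a\\0&0&1\end{bmatrix},$$
$$T=\begin{bmatrix}1&0&i\tau\\0&1&0\\0&0&1\end{bmatrix}\qquad\text{and}\qquad
J=\begin{bmatrix}0&0&1\\0&z&0\\1&0&0\end{bmatrix}.$$
\end{proposition}

\begin{proof}
\emph{The stabiliser.} Conjugating by a Heisenberg isometry, we may assume that $o$ is full-sized and that the positive number $\sqrt a$ is a shortest vector. Then $R\in\Gamma_\infty$. Since $k$ is odd, Lemma \ref{centre}(i) shows that $P=T_{(\sqrt a,\tau)}\in\Gamma_\infty$. The projections of $R$ and $P$ generate $\Delta$, so $\Gamma_\infty=\langle R,P,T\rangle$. Every $\Gamma_\infty$-orbit in $\Heis$ meets the hexagonal prism
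$$\Sigma=\{(\zeta,t):\ |\zeta|\le|\zeta-\lambda|\text{ for all }\lambda\in\Lambda,\ \ |t|\le\tau\}.$$

\emph{The covering.} On $\Sigma$ we have $|\zeta|^2\le a/3$. So for $x\in\Sigma$, in both cases of (\ref{two}),
\begin{equation}\label{cover}
\delta(x,o)^2=\frac{|\zeta|^4+t^2}{4}\le\frac{a^2}{36}+\frac{\tau^2}{4}\le\frac79 .
\end{equation}
In other words, $\Sigma$ lies strictly inside the isometric sphere centred at $o$. By (\ref{packing}), $o$ is the only full-sized point of $\Sigma$. Hence $\Gamma_\infty$ acts transitively on the full-sized points.

\emph{The element $J$.} Choose $g\in\Gamma$ with $g(o)=q_\infty$. Then $g(q_\infty)$ is full-sized. Multiplying $g$ on the left by an element of $\Gamma_\infty$, we may assume that $g(q_\infty)=o$. Thus $g=J_\varepsilon$ for some $\varepsilon$, as in (\ref{J}).

The point $gP(o)$ has $c=[P(o),o]=|z|=1$. It is therefore full-sized, and so it lies over a point of $\Lambda$. On the other hand it lies over $\varepsilon\sqrt a/z$. Hence $\varepsilon/z$ is a sixth root of unity. Multiplying $g$ by a power of $R$, we find that $J=J_z\in\Gamma$.

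\emph{Generation.} Let $H=\langle R,P,T,J\rangle\le\Gamma$ and let $x\in\mathcal{C}$. Move $x$ into $\Sigma$ by an element of $\Gamma_\infty$, which does not change $c(x)$. Then either $Jx=q_\infty$, or by (\ref{bracket}) and (\ref{cover})
$$c(Jx)=[x,o]=c(x)\,\delta(x,o)\le\frac{\sqrt7}{3}\,c(x).$$
Since $c\ge1$ on $\mathcal{C}$, finitely many repetitions of this step bring $x$ to $q_\infty$. So $H$ is transitive on the $\Gamma$-orbit of $q_\infty$. It also contains $\Gamma_\infty$, and therefore $H=\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By (\ref{two}) and Proposition \ref{generators}, a group with $V<1/2$ has $V=1/4$ and $k\in\{1,3\}$, and it is determined up to conjugacy by $k$. The groups $G_1$ and $G_2$ have covolume $\pi^2/27<1/2$, so they satisfy $V<1/2$. It remains to compute $k$ for each of them. Since $k$ is unchanged by dilations, we may do so without normalising.

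The translation $T_{(\lambda,v)}$ lies in $G_1$ exactly when $\lambda\in\mathcal{O}_3$ and $(-|\lambda|^2+iv)/2\in\mathcal{O}_3$. It lies in $G_2$ exactly when $\lambda\in\mathcal{O}_3$ and $(-|\lambda|^2+iv)/2\in\theta^{-1}\mathcal{O}_3$. For any $\lambda\in\mathcal{O}_3$, the value $v=\sqrt3|\lambda|^2$ satisfies both conditions. So both groups have $\Lambda=\mathcal{O}_3$ and $A=\sqrt3/2$. Taking $\lambda=0$ gives $\tau=\sqrt3$ for $G_1$ and $\tau=1/\sqrt3$ for $G_2$. Thus $k=2A/\tau$ equals $1$ for $G_1$ and $3$ for $G_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Conjugate $\Gamma$ so that it has a cusp at $q_\infty$. If $\Gamma$ is conjugate to neither $G_1$ nor $G_2$, then Theorem \ref{main1} gives
$$\operatorname{vol}(\HC/\Gamma)\ge V\ge\frac12>\frac{\pi^2}{27}.$$
Otherwise the volume is $\pi^2/27$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hurwitz}]
Let $N$ be the normaliser of $\pi_1(M)$ in $PU(2,1)$. It is a non-uniform lattice, and the automorphism group of $M$ is $N/\pi_1(M)$. The Gauss--Bonnet formula gives $\operatorname{vol}(M)=8\pi^2\chi(M)/3$ (see \cite{HP}). By Theorem \ref{main2},
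$$|N/\pi_1(M)|=\frac{\operatorname{vol}(M)}{\operatorname{vol}(\HC/N)}\le72\chi(M),$$
with equality exactly when $N$ is conjugate to $G_1$ or $G_2$. Finally, if $\pi_1(M)$ is normal in $G_i$, then $G_i\le N$, and the minimality of the covolume of $G_i$ forces $N=G_i$.
\end{proof}

\end{document}
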